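\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calR}{\mathcal{R}}

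\title{The Least Morse Index of a Constant Mean Curvature Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Morse index of a closed surface of constant mean curvature counts the independent ways to decrease its area while preserving the enclosed volume.
Lima, de Sousa Neto and Rossman conjectured that in Euclidean three-space it is at least nine, unless the surface is a round sphere.
We prove this for all immersed tori.
The bound is attained by the three-lobed Wente torus, and any other torus that attains it must have spectral genus three.
We also show that the index exceeds half the square of the spectral genus.
The proof bounds the index by the number of half periods covered by one half of the spectral curve, and expresses that number as a weighted count of double points.
\end{abstract}

\section{Introduction}

Every closed surface of constant mean curvature (CMC) in $\bbR^3$ other than a round sphere is unstable~\cite{Barbosa1984}.
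Since Wente's construction of CMC tori~\cite{Wente1986}, it has made sense to ask which of these surfaces is the least unstable.
Instability is measured by the Morse index $\ind(f)$, the largest dimension of a space of volume-preserving variations on which the second variation of area is negative definite.
On numerical evidence, Lima, de Sousa Neto and Rossman~\cite{Lima2001} conjectured that the index is always at least $9$.
We prove their conjecture for tori (Theorem~\ref{thm:main}): every CMC immersion $f$ of a torus into $\bbR^3$ satisfies
\[
\ind(f)\geq9,
\]
with equality for the three-lobed Wente torus.
No symmetry is assumed, and the spectral curve may be singular and of any genus.

The difficulty is that there are very many CMC tori.
They are described by hyperelliptic spectral curves~\cite{Pinkall1989,Hitchin1990,Bobenko1991}, which occur in every genus $g\geq2$~\cite{Ercolani1993,Jaggy1994} and are cut out by transcendental closing conditions.
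These conditions have been solved globally for $g=2$, by Carberry, Kilian, Klein and Schmidt~\cite{Carberry2023}.
In higher genus, the Whitham deformations of Hasse, Ogilvie and Schmidt~\cite{Hasse2026}, and their extension to nodal curves by Ogilvie~\cite{Ogilvie2026}, describe the moduli space locally.
The paper~\cite{Ogilvie2026}, which was our starting point, lists the minimization of natural functionals among the uses of opening double points.
We use double points for the same purpose, but we count them instead of opening them.

The part $\Sigma_+$ of the spectral curve over the unit disc has a natural holomorphic map $M$ to the dual torus.
Apart from the branch points, the preimages of the four half periods come in pairs, and we let $m$ be the number of these pairs (Definition~\ref{def:m} treats the degenerate cases).
A sum of squares identity for the second variation shows that $\ind(f)\geq2m+1$ (Lemma~\ref{lem:lower}).
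On the other hand, the Floquet multipliers map the spectral curve to $(\bbC^\times)^2$.
Intersecting the image with a small translate of itself writes $2m$ as a sum of nonnegative local terms (Lemmas~\ref{lem:count} and~\ref{lem:local}).
The closing conditions force a pair of cusps at a half period.
These contribute at least $8$, except for one type of cusp, which contributes at least $4$ and forces a further $2$ elsewhere.
The last $2$ come from the pigeonhole principle if $g\geq4$, and from the topology of the boundary curve $M(\partial\Sigma_+)$ if $g\leq3$.

Earlier work on the index of CMC tori is of two kinds.
The first treats the symmetric Wente tori, which are given by elliptic functions~\cite{Abresch1987,Walter1987}.
Rossman~\cite{Rossman2001} shows that they have index at least $7$, and that the two simplest have index at least $9$ and $8$.
In~\cite{Lima2001} the bound for this family is raised to $8$ by numerical computation.
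The second kind treats all tori: Rossman~\cite{Rossman2002} gives lower bounds that grow linearly and quadratically with the spectral genus, in analogy with the area bounds of~\cite{Ferus2001}.
Our count also gives a bound of this kind, namely $\ind(f)\geq\frac12g^2+1$.
The model for a sharp result is Urbano's theorem~\cite{Urbano1990} that the Clifford torus has the least index among closed minimal surfaces in $\bbS^3$ other than the equator, which is a key step in the proof of the Willmore conjecture~\cite{Marques2014}.

Section~\ref{sec:background} fixes notation and states the results that we quote.
Section~\ref{sec:second} relates the second variation to $M$, and Section~\ref{sec:count} counts double points.
Section~\ref{sec:low} treats spectral genus two and three, which completes the lower bound.
Section~\ref{sec:least} shows that the bound is attained and collects the results.

\subsection{Background}
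\label{sec:background}

Let $f\colon\bbC/\Gamma\to\bbR^3$ be a conformal immersion of mean curvature $1$.
We scale the coordinate $z$ so that the metric is $4e^{2u}|\dd z|^2$ and the principal curvatures are $1\pm e^{-2u}$.
Write $U=e^u$, $V=e^{-u}$, $\partial=\partial_z$ and $\db=\partial_{\bar z}$.
The Gauss equation is the sinh-Gordon equation $\partial\db u=V^2-U^2$.
The second variation is $4Q(\phi)$, where
\[
Q(\phi)=\int|\db\phi|^2-2(U^2+V^2)|\phi|^2=\langle\calJ\phi,\phi\rangle,
\qquad
\calJ=-\partial\db-2(U^2+V^2).
\]
Integrals and norms are taken over a fundamental domain with the flat measure.
By definition, $\ind(f)$ is the index of $Q$ on the periodic functions with $\int U^2\phi=0$.
It is unchanged if we use complex functions and complex dimensions.

The sinh-Gordon equation is the compatibility condition of
\begin{equation}
\label{eq:lax}
\partial\Psi=\begin{pmatrix}\frac12\partial u&\lambda^{-1}V\\-U&-\frac12\partial u\end{pmatrix}\Psi,
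\qquad
\db\Psi=\begin{pmatrix}-\frac12\db u&U\\-\lambda V&\frac12\db u\end{pmatrix}\Psi.
\end{equation}
Let $\Sigma$ be the \emph{normalization} of the spectral curve, and call its genus $g$ the spectral genus.
Let $\Lambda=\{\kappa\in\bbC\mid\Imag(\kappa\bar\gamma)\in\pi\bbZ\text{ for all }\gamma\in\Gamma\}$ be the dual lattice, which we also regard as a subset of $\bbR^2$, and let $E=\bbC/\Lambda$.
The four points $c\in E$ with $2c=0$ are the \emph{half periods}.
We use the following standard facts~\cite{Hitchin1990,Bobenko1991}; see also~\cite[Section~2]{Carberry2016}.
\begin{itemize}
\item[(S1)]
$\Sigma$ is a compact curve $\nu^2=\lambda a(\lambda)$.
It is branched over $0$, $\infty$, $g$ points of the punctured unit disc, and their reflections in $\bbS^1$.
It has the hyperelliptic involution $\sigma$ and an antiholomorphic involution $\rho$ that covers $\lambda\mapsto\bar\lambda^{-1}$ and fixes the points over $\bbS^1$.
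We write $\Sigma^\circ$ for the part over $\bbC^\times$, $\Sigma_+$ for the part over $|\lambda|<1$, and $p_0$ for the point over $0$.
\item[(S2)]
Locally on $\Sigma^\circ$ there is a holomorphic family of nonzero solutions of~\eqref{eq:lax} with $\Psi(z+\gamma)=\exp(P\gamma+M\bar\gamma)\Psi(z)$ for $\gamma\in\Gamma$.
The equations
\[
M=q_1+iq_2,\qquad P=-q_1+iq_2
\]
define a holomorphic map $q=(q_1,q_2)\colon\Sigma^\circ\to\bbC^2/\Lambda$ with $\sigma^*q=-q$ and $\rho^*q=\bar q$.
\item[(S3)]
Near $p_0$ there is a $\sigma$-odd branch of $q$, for which $P$ has a simple pole and $M$ has a zero at $p_0$.
\item[(S4)]
There is a \emph{Sym point} $p_*\in\partial\Sigma_+$ with $2q(p_*)=0$ and $\dd q(p_*)=0$.
We put $\lambda_*=\lambda(p_*)$.
\end{itemize}
Thus $M\colon\Sigma_+\to E$ is holomorphic up to the boundary, and $q$ is a half period at each branch point in $\Sigma^\circ$.
Let $n(x)$ be the number of preimages of $x\in E$ in the open surface $\Sigma_+$, with multiplicity, and put
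\[
S(y)=\sum_{2x=y}n(x).
\]
We split $q$ into $\theta=\Real q_1+i\Real q_2\in E$ and $\eta=\Imag q_1+i\Imag q_2\in\bbC$, so that
\[
M=\theta+i\eta,\qquad\bar P=-\theta+i\eta,\qquad\eta=0\text{ on }\partial\Sigma_+.
\]
The Jacobian of $\theta$ has the sign $-\varepsilon$, where in any local coordinate
\begin{equation}
\label{eq:sign}
\varepsilon=\sign\big(|P'|^2-|M'|^2\big)=\sign\Imag\big(\bar q_1'q_2'\big).
\end{equation}
For a unit vector $e\in\bbR^2$ put $q_e=e_2q_1-e_1q_2$.
Then $\dd q_e=b_e(\lambda)\,\dd\lambda/(\lambda\nu)$ for a polynomial $b_e$ with $g+1$ roots in $\bbC^\times$.

The quotient $\dd M/\dd P$ is a rational function of $\lambda$ that vanishes at $0$ and preserves $\bbS^1$.
Its degree is $g+1$ minus the number of common roots of the $b_e$.
By~\cite[Theorem~3.2]{Carberry2016}, for $g>0$ its winding number on $\bbS^1$ is at most its degree minus $2$ in absolute value.
Hence (S4) forces $g\geq2$.
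If $g=2$, then the quotient is a multiple of $\lambda(1-\bar\beta\lambda)/(\lambda-\beta)$ with $0<|\beta|<1$, whose values on $\bbS^1$ omit an arc.
This gives:
\begin{itemize}
\item[(S5)]
If $g=2$, then $\dd M$ has no zeros in $\Sigma_+$, and for an open set of directions $e$ the only root of $b_e$ on $\bbS^1$ is a simple root at $\lambda_*$.
\end{itemize}

Let $\Lambda_0\subset\Lambda$ be the group of periods of $\dd q$.
It has rank $2$, since otherwise some $q_e$ would be a $\sigma$-odd function of degree $2$, which is impossible for $g\geq2$.
Put $N=[\Lambda:\Lambda_0]$.
The map $q$ lifts to $\bbC^2/\Lambda_0$ with the same symmetries and the same branch at $p_0$, and we write $n_0$ and $S_0$ for the corresponding counts.
The main theorem of~\cite{Carberry2023} gives:
\begin{itemize}
\item[(S6)]
If $g=2$, then the lattice dual to $\Lambda_0$ has a basis whose multipliers at $p_*$ are $\pm e^{i\varphi_1}$ and $\pm e^{i\varphi_2}$, with $\varphi_1,\varphi_2>0$ and $\varphi_1+\varphi_2<\pi$.
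The point $(\varphi_1,\varphi_2)$ determines $(\Sigma,\lambda_*)$ up to rotation of $\lambda$.
\end{itemize}

\section{The Second Variation and the Spectral Curve}
\label{sec:second}

This section converts the index problem into a counting problem for $M$.
Lemma~\ref{lem:squares} shows that $Q$ decreases along a recursion whose eigenfunctions are built from solutions of~\eqref{eq:lax}.
As in Stein's inertia argument for matrices~\cite{Stein1952}, the sign of $Q$ is then governed by the position of $\lambda$ relative to $\bbS^1$.
This gives the lower bound of Lemma~\ref{lem:lower} and the upper bound of Lemma~\ref{lem:upper}.
The use of holomorphic sections as test variations follows the idea of Micallef and Moore~\cite{Micallef1988}.

\begin{lemma}
\label{lem:squares}
Let $\phi,\phi_+,\phi_-,\phi'$ be $H^1$ functions with the same unitary multipliers along $\Gamma$, such that
\begin{equation}
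\label{eq:recursion}
\db\phi_+=U^2\phi,\qquad\db\phi_-=V^2\phi,\qquad\db\phi'=-2(V^2\phi_++U^2\phi_-).
\end{equation}
Then $Q(\phi)-Q(\phi')=\|D_0\|^2+2\|D_+\|^2+2\|D_-\|^2$, where
\[
D_0=\partial\phi+2(\phi_++\phi_-),\qquad
D_+=U\partial(V^2\phi_+)-V\phi',\qquad
D_-=V\partial(U^2\phi_-)-U\phi'.
\]
\end{lemma}
\begin{proof}
Put $Q_1=2\|U\phi\|^2+2\|V\phi\|^2-4\|\phi_++\phi_-\|^2$.
Integration by parts gives $\|\partial\phi\|=\|\db\phi\|$ and $\langle\partial\phi,\phi_++\phi_-\rangle=-\|U\phi\|^2-\|V\phi\|^2$.
Hence $\|D_0\|^2=Q(\phi)-Q_1$.

The commutator of $\partial-\partial u$ and $\db+\db u$ is $2\partial\db u=2(V^2-U^2)$.
Applying this to $V\phi_+$ gives
\[
\|U\partial(V^2\phi_+)\|^2-\|U\phi\|^2=2\int(V^4-1)|\phi_+|^2.
\]
The same holds for $\phi_-$ with $U$ and $V$ exchanged.
Since $UV=1$, adding the two identities yields
\[
Q_1=2\|U\partial(V^2\phi_+)\|^2+2\|V\partial(U^2\phi_-)\|^2-\|\db\phi'\|^2.
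\]
Finally $\langle\partial(V^2\phi_++U^2\phi_-),\phi'\rangle=\frac12\|\db\phi'\|^2$, so $2\|D_+\|^2+2\|D_-\|^2=Q_1-Q(\phi')$.
\end{proof}

For a solution $\Psi$ of~\eqref{eq:lax}, differentiation shows that
\begin{equation}
\label{eq:squared}
\phi=\Psi_1\Psi_2,\qquad\phi_+=\tfrac12U\Psi_1^2,\qquad\phi_-=-\tfrac12\lambda^{-1}V\Psi_2^2,\qquad\phi'=\lambda^{-1}\phi
\end{equation}
solve~\eqref{eq:recursion} with $D_0=D_\pm=0$.
In particular $\calJ(\Psi_1\Psi_2)=0$.
Multiplication by a holomorphic exponential preserves~\eqref{eq:recursion}, and it can make these functions periodic exactly when $M$ is a half period.

\begin{definition}
\label{def:m}
A point $p\in\Sigma_+\setminus\{p_0\}$ with $2q(p)=0$ is \emph{exceptional} if it is not a branch point or if $\dd q(p)=0$.
Let $K$ be the set of $p\in\Sigma_+\setminus\{p_0\}$ with $2M(p)=0$ that are not exceptional.
Write $k(p)$ for the order of $M-M(p)$ at $p$, and $g'$ for the number of branch points in $K$.
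We define $m$ by
\[
2m=\sum_{p\in K}k(p)-g'.
\]
\end{definition}

This is an integer, because $K$ is $\sigma$-invariant and $k$ is odd at branch points.

\begin{lemma}
\label{lem:lower}
Every CMC torus satisfies $\ind(f)\geq2m+1$.
Further, the index of $Q$ on all periodic functions is $\ind(f)+1$.
\end{lemma}
\begin{proof}
Near $p\in K$ choose a branch of $q$, and put $c=M(p)\in\frac12\Lambda$ and $\tilde P=P+\bar c$.
Let $Y$ be the triple $(\phi,\phi_+,\phi_-)$ of~\eqref{eq:squared} multiplied by $\exp(-2\tilde Pz)$.
Its multipliers are $\exp(2(M-c)\bar\gamma)$, so its Taylor coefficients at $p$ of order less than $k(p)$ are periodic.
Let $\calE$ be the span of the functionals that extract these coefficients, over all $p\in K$.
The germs $\lambda$ and $\tilde P$ act on $\calE$ as commuting operators.
For $v\in\calE$ let $Y_v$ be the resulting periodic triple and $\phi_v$ its first entry.

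The triple $Y_v$ solves~\eqref{eq:recursion} with $\phi'=\phi_{\lambda^{-1}v}$, and
\begin{equation}
\label{eq:defect}
(D_0,UD_+,VD_-)=-2Y_{\tilde Pv}.
\end{equation}
So Lemma~\ref{lem:squares} reads $Q(\phi_v)-Q(\phi_{\lambda^{-1}v})=\|Y_{\tilde Pv}\|_*^2$ for a weighted $L^2$ norm.
Since $\lambda^jv\to0$ as $j\to\infty$, summation gives
\begin{equation}
\label{eq:series}
Q(\phi_v)=-\sum_{j\geq1}\|Y_{\lambda^j\tilde Pv}\|_*^2.
\end{equation}

We claim that the subspace $\{v\mid Y_{\lambda^jv}=0\text{ for all }j\geq1\}$ is zero.
It is invariant under $\lambda$, hence under $\lambda^{-1}$, and then under $\tilde P$ by~\eqref{eq:defect}.
If it were nonzero, it would contain a common eigenvector of $\lambda$ and $\tilde P$.
Now $\tilde P(p)=\overline{2i\eta(p)}$ is odd under $\sigma$, and on $K$ it vanishes only at the branch points.
So $(\lambda,\tilde P)$ separates the points of $K$, and at each of them one of these two functions is a local coordinate.
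A common eigenvector is therefore a multiple of evaluation at one point.
But $Y$ does not vanish identically at any point of $K$, which proves the claim.
By~\eqref{eq:series}, the form $v\mapsto Q(\phi_v)$ is thus negative semidefinite with null space $\ker\tilde P$.
This has dimension $g'$, so the form has index $2m$.
By~\eqref{eq:recursion}, every $\phi_v$ satisfies $\int U^2\phi_v=\int V^2\phi_v=0$.

One more direction is supplied by the test function of~\cite{Barbosa1984}.
Let $h$ be the support function of $f$, with the sign for which the unit sphere has $h=1$.
It satisfies $\calJ h=-2U^2$ and Minkowski's formula $\int U^2h=\int U^2$.
Integrating the first equation gives $\int V^2h=0$.
Hence $1-h$ preserves volume, $\calJ(1-h)=-2V^2$, and $Q(1-h)=-2\int V^2<0$.
It is $Q$-orthogonal to every $\phi_v$, so $\ind(f)\geq2m+1$.
The second statement holds because $Q(h)=-2\int U^2<0$ and the volume-preserving functions are the $Q$-orthogonal complement of $h$.
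\end{proof}

The next lemma is needed only to show that our bound is attained.
It does not use (S4), so it applies to any lattice of periods of $u$.

\begin{lemma}
\label{lem:upper}
For $y\in E\setminus\{0\}$, the index of $Q$ on the functions with multipliers $\exp(y\bar\gamma-\bar y\gamma)$ is at most $S(y)$.
\end{lemma}
\begin{proof}
On these functions $\db$ is invertible, so~\eqref{eq:recursion} defines a compact operator $\calR\colon\phi\mapsto\phi'$ on $H^1$.
Decompose $H^1=G_>\oplus G_=\oplus G_<$ into its spectral subspaces for modulus greater than, equal to, and less than $1$.
On $G_<$ we have $Q(\phi)\geq Q(\calR^j\phi)\to0$ by Lemma~\ref{lem:squares}.

The number $\lambda^{-1}$ is an eigenvalue of $\calR$ when~\eqref{eq:recursion} has a nonzero solution with $\phi'=\lambda^{-1}\phi$.
By~\eqref{eq:squared}, this system is the symmetric square of the $\db$-equation in~\eqref{eq:lax}.
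If $2q=0$ over $\lambda$, then the symmetric square of the holonomy is unipotent, and there is no solution because $y\neq0$.
Near any other $\lambda$, the three symmetric products of $\Psi(p)$ and $\Psi(\sigma p)$ form a frame that is holomorphic in $\lambda$.
In this frame the system splits into three Cauchy--Riemann equations for functions with constant multipliers.
By Fourier series, these have a solution when $2M(p)=y$, when $0=y$, and when $2M(\sigma p)=y$, respectively.
The algebraic multiplicity is the order of vanishing of $2M-y$, since it is invariant under holomorphic changes of frame~\cite{Gohberg1971}.
Hence $\dim G_>=S(y)$.

If $2M-y$ vanishes to order $k$ at a point of $\partial\Sigma_+$, then so does $2q-y$, by reality.
The first $k$ Taylor coefficients of $\Psi_1\Psi_2$ then have the required multipliers and form a Jordan chain of $\calR$.
So $G_=\subset\ker\calJ$, and $Q\geq0$ on $G_=\oplus G_<$.
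\end{proof}

\section{Counting Double Points}
\label{sec:count}

We now compute $m$ in a second way.
Lemma~\ref{lem:count} expresses $S(y)$ through the intersections of the curve $q(\Sigma^\circ)$ with its translate by $y$.
Letting $y\to0$ gives the formula~\eqref{eq:main} for $2m$, whose terms are estimated in Lemma~\ref{lem:local}.
Until Corollary~\ref{cor:six} we do not use (S4), and everything holds equally for $\Lambda_0$ in place of $\Lambda$.

The nearest relative of this count is the adjunction argument of Treibich and Verdier~\cite{Treibich1990}, which bounds the genus of a compact hyperelliptic tangential cover of an elliptic curve.
Here the cover has a boundary, and $q(\Sigma^\circ)$ has infinitely many double points.
Asymptotically there is one for each lattice point, as for the Fermi curves in~\cite{Schmidt2002}.
The real structure lets us discard exactly these.

For $y\in E$ consider the solutions $(p,p')\in\Sigma^\circ\times\Sigma^\circ$ of
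\begin{equation}
\label{eq:pairs}
q(p)+q(p')=y.
\end{equation}
By (S3), for large $r_0$ the set $\{|\eta|>r_0\}$ consists of two ends, which are exchanged by $\rho$.
On each end $\theta$ is a local diffeomorphism and $\eta$ is a diffeomorphism onto the exterior of a disc.
A solution has $\eta(p')=-\eta(p)$, so on the ends $p'=\sigma p$ or $p'=\rho p$.
The first alternative requires $y=0$, and the solutions of the second kind are isolated there.
As $\Sigma^\circ\times\Sigma^\circ$ contains no compact curves, all solutions are isolated, apart from the curve $p'=\sigma p$ for $y=0$.

Call $y\neq0$ \emph{regular} if it is a regular value of $2\theta$ on $\Sigma_+\setminus\{p_0\}$ and does not lie in $2M(\partial\Sigma_+)$.
For regular $y$ we give each solution of~\eqref{eq:pairs} a \emph{weight}.
The \emph{conjugate} solutions $(p,\rho p)$ and $(\rho p,p)$, with $p\in\Sigma_+$, are simple, and each has weight $\frac12(1-\varepsilon(p))$.
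The weight of any other solution is half its multiplicity.
All weights are nonnegative, and they vanish on the ends.

\begin{lemma}
\label{lem:count}
For regular $y$, the sum of the weights is $S(y)$.
\end{lemma}
\begin{proof}
Fix $r>r_0$ such that no solution has $|\eta(p)|=r$.
On the end at $p_0$ we have $\theta=\vartheta(\eta)$ for an odd function $\vartheta(\eta)=-i\eta+O(|\eta|^{-1})$.
Extend $\vartheta$ to a smooth odd map $\bbC\to\bbC$, and let $D$ be the degree over $y$ of $2\vartheta\colon\{|\eta|\leq r\}\to E$.

Regard $q$ as an oriented proper cycle $\calC$ in $E\times\bbC$, with coordinates $(\theta,\eta)$.
Since $\sigma^*q=-q$, the number of solutions with $|\eta|<r$, with multiplicity, is the intersection number of $\calC$ and $\calC+y$ in this region.
Let $\calC'$ be the sum of the graphs $\theta=\pm\vartheta(\eta)$, oriented to agree with $\calC$ on the ends.
The reflection $\eta\mapsto-\eta$ is homotopic to the identity, and it reverses the compact cycle $\calC-\calC'$.
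So this cycle is a boundary in $\{|\eta|\leq r_0\}$, and we may compute the intersection number with $\calC'$.
Neither graph meets its own translate, and the two mixed intersections are given by $2\vartheta(\eta)=\pm y$.
Their signs are those of the Jacobian of $\vartheta$, since both signs are positive on the ends.
Hence there are $2D$ solutions.

Now remove $\{|\eta|>r\}\cup\{p_0\}$ from $\Sigma_+$, and fill the hole with the disc $\{|\eta|\leq r\}$.
Its standard orientation is the correct one, because $\eta$ is asymptotic to a multiple of $\bar\zeta^{-1}$ for a coordinate $\zeta$ at $p_0$.
Together $\theta$ and $\vartheta$ define a map $\Sigma_+\to E$.
It differs from $M$ by a $\bbC$-valued function that vanishes on $\partial\Sigma_+$, so the two maps have the same local degrees.
Thus $S(y)=D-\sum\varepsilon(p)$, where the sum is over the $p\in\Sigma_+$ with $|\eta(p)|<r$ and $2\theta(p)=y$.
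This is the sum of the weights.
\end{proof}

Near $p\in\partial\Sigma_+$, after a rotation of $\bbR^2$, there is a coordinate $t$ in which $\Sigma_+=\{\Imag t>0\}$ and
\begin{equation}
\label{eq:type}
q-q(p)=\big(t^k,\ \delta t^l+O(t^{l+1})\big),\qquad1\leq k<l,\quad\delta\in\bbR^\times.
\end{equation}
We call $(k,l)$ the \emph{type} of $p$, so a Sym point has $k\geq2$.
At a point of type $(2,3)$ the boundary curve has a cusp, whose two branches enclose a thin horn.
If $\delta>0$, then $M$ covers a neighborhood of the cusp once but misses the horn, and we call the cusp \emph{open}.
If $\delta<0$, then the horn is covered twice, and we call the cusp \emph{overlapping}.

Open cusps carry less weight, but they force something else to happen in the interior.
The function $\Phi$ in the following proof is the analogue of the Schwarz potential of a quadrature domain, whose change of sign at such a cusp is familiar from the obstacle problem~\cite{Sakai1991}.

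\begin{lemma}
\label{lem:minimum}
If there is an open cusp, then there is $p\in\Sigma_+\setminus\{p_0\}$ with $\eta(p)=0$ and $|P'(p)|\leq|M'(p)|$.
In all cases $\dd M(p_0)\neq0$.
\end{lemma}
\begin{proof}
The form $\Real\big((P+\bar M)\,\dd M\big)$ is well defined, closed and $\sigma$-invariant on $\Sigma_+\setminus\{p_0\}$, and it vanishes at the points of $\partial\Sigma_+$.
The quotient by $\sigma$ is a punctured disc, so the form has no periods.
Hence it equals $\dd\Phi$, where $\Phi$ and $\dd\Phi$ vanish on $\partial\Sigma_+$, and $\Delta\Phi=2|M'|^2$.
Near $p_0$ we have $\Phi=\varrho\log|\zeta|+O(1)$ with $\varrho=\Res_{p_0}P\,\dd M$.
Green's formula gives $\pi\varrho=-\int_{\Sigma_+}|M'|^2<0$.
So $\dd M(p_0)\neq0$, and $\Phi\to+\infty$ at $p_0$.

At an open cusp,~\eqref{eq:type} gives $\Phi(is)=-\frac45\delta s^5+O(s^6)$, which is negative for small $s>0$.
So $\Phi$ attains its minimum at an interior point $p$.
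Near $p$, up to a constant,
\[
\Phi=\tfrac12|M-M(p)|^2+\Real\int_p\big(P+\overline{M(p)}\big)\,\dd M.
\]
If $\eta(p)\neq0$, or if $\eta(p)=0$ and $|P'(p)|>|M'(p)|$, then the harmonic term dominates in some direction and $p$ is not a minimum.
\end{proof}

Choose a generic direction $e$, and let $y\to0$ through regular positive multiples of $e$.
For $0<|\lambda|\leq1$ define a number $x(\lambda)$ as follows.
If $|\lambda|=1$ and the points over $\lambda$ have type $(k,l)$ and satisfy $2q=0$, then $x(\lambda)=k$.
If an exceptional point $p$ lies over $\lambda$, then $x(\lambda)=k(p)-1$ if $p$ is a branch point, and $x(\lambda)=2k(p)$ if it is not.
Otherwise $x(\lambda)=0$.
For small $y$ the number $S(y)$ is then equal to
\begin{equation}
\label{eq:S}
S=1+g+2m+\sum_\lambda x(\lambda).
\end{equation}
Indeed, $p_0$ contributes $1$ by Lemma~\ref{lem:minimum}, and any other interior preimage $p$ of a half period contributes $k(p)$.
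A pair $p,\sigma p$ on the boundary contributes those of the $2k$ solutions of $M(t)-M(p)=\pm y/2$ that have $\Imag t>0$, and there are $k$ of them.
We likewise write $S_0$ for $S_0(y)$.

The solutions of positive weight lie in a compact set, and there are at most $2S$ of them.
After passing to a subsequence, they converge with constant weights to solutions of $q(p)+q(p')=0$.
Let $w(\lambda)$ be the total weight that converges to pairs with both entries over $\{\lambda,\bar\lambda^{-1}\}$.
The remaining weight, which we call $\Delta$, converges to \emph{mixed} pairs.
These are isolated and not conjugate, so $\Delta$ is the number of unordered mixed solutions of $q(p)+q(p')=0$, with multiplicity.
Let $r(\lambda)$ be the number of roots of $b_e$ in $\{\lambda,\bar\lambda^{-1}\}$, and define the \emph{surplus} $s(\lambda)=w(\lambda)-r(\lambda)-x(\lambda)$.
Since $\sum r(\lambda)=g+1$, Lemma~\ref{lem:count} and~\eqref{eq:S} give
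\begin{equation}
\label{eq:main}
2m=\Delta+\sum_{0<|\lambda|\leq1}s(\lambda).
\end{equation}

\begin{lemma}
\label{lem:local}
Every surplus is nonnegative.
More precisely, let $p$ lie over $\lambda$.
\begin{enumerate}
\item[(i)]
If $|\lambda|<1$, $\eta(p)=0$ and $|P'(p)|\leq|M'(p)|$, then $s(\lambda)\geq2$.
If $p$ is an exceptional branch point, then $s(\lambda)\geq4$.
\item[(ii)]
If $|\lambda|=1$ and $p$ has type $(k,l)$, then $s(\lambda)\geq(k-1)(l-1)$.
\item[(iii)]
If $|\lambda|=1$, $2q(p)=0$ and $k\geq2$, then $s(\lambda)\geq4$ for an open cusp, $s(\lambda)\geq8$ for an overlapping cusp, and $s(\lambda)\geq9$ for all other types.
\end{enumerate}
\end{lemma}
\begin{proof}
We use repeatedly that the intersection multiplicity $I(F,G)$ of two plane curve germs is at least the product of their orders.

We first count the solutions near $(p,\sigma p)$, for any $p\in\Sigma^\circ$.
They are given by $q(t)-q(t')=y$ in a coordinate at $p$.
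Write $q_e(t)-q_e(t')=(t-t')F$ and $e\cdot(q(t)-q(t'))=(t-t')G$.
The equations become $F=0$ and $(t-t')G=|y|$, so there are $I(F,t-t')+I(F,G)$ solutions.
The first term is the order of $\dd q_e$ at $p$.
The second is at least $(k-1)(l-1)$, where $k<l$ are the two orders of vanishing that occur among the linear combinations of the components of $q-q(p)$.
None of these solutions is conjugate.
Summing over the points over $\{\lambda,\bar\lambda^{-1}\}$ and halving, we get weight at least
\begin{equation}
\label{eq:diagonal}
r(\lambda)+(k-1)(l-1).
\end{equation}
This proves nonnegativity and (ii) whenever $x(\lambda)=0$.

\emph{Interior points that are not branch points.}
Suppose that $\eta(p)=0$.
Then $\{p,\sigma\rho p\}$ and $\{\sigma p,\rho p\}$ solve~\eqref{eq:pairs} with $y=0$, and they add at least $2$ to $w(\lambda)$.
If $p$ is exceptional, then $(p,p)$ is a solution of multiplicity at least $k(p)$, and so are its three images under $\sigma$ and $\rho$.
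They add at least $2k(p)=x(\lambda)$.
In both cases $s(\lambda)\geq2$.

\emph{Branch points.}
Here $q-q(p)$ is odd in a suitable coordinate, so $k$ and $l$ are odd.
If $p$ is exceptional, then $k\geq3$, $l\geq5$ and $k(p)\leq l$, so~\eqref{eq:diagonal} gives $s(\lambda)\geq l-1\geq4$.
Otherwise consider the solutions near $(p,\rho p)$ and $(\rho p,p)$.
If $|P'(p)|<|M'(p)|$, then these are conjugate with $\varepsilon=-1$, and their weight is $2$.
If $|P'(p)|=|M'(p)|\neq0$, then by~\eqref{eq:sign} we may rotate so that $q-q(p)=(t,O(t^3))$.
The solution $(p,\rho p)$ then has multiplicity at least $3$.
The conjugate solutions near it lie on a line $\Real t=\mathrm{const}$, along which their signs alternate.
So the weight is at least $3-1=2$.
This proves (i).

\emph{Boundary points with $2q(p)=0$.}
The solutions $(p,p)$ and $(\sigma p,\sigma p)$ have multiplicity at least $kl$.
The conjugate solutions near them correspond to the $t$ with $\Imag t>0$ and $2\Real(q(t)-q(p))=\pm y$.
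Let $T$ be the sum of their signs $\varepsilon$.
With~\eqref{eq:diagonal} and $x(\lambda)=k$ we obtain
\[
s(\lambda)\geq(k-1)(l-1)+kl-T-k.
\]
As $e$ is generic, $q_e-q_e(p)$ has order $k$, so its real part vanishes on $k$ analytic arcs that enter the upper half-plane.
Along each arc $\Real(e\cdot q)$ is constant or strictly monotone near $t=0$, so each arc carries at most one such $t$.
Hence $T\leq k$ and $s(\lambda)\geq(k-1)(l-1)+k(l-2)$.
This proves (ii), and it gives $s(\lambda)\geq10$ when $k\geq2$ and the type is not $(2,3)$ or $(2,4)$.
For these two types the arcs have directions $\arg t=\frac\pi4,\frac{3\pi}4$, and each carries exactly one solution.
By~\eqref{eq:sign} its sign is that of $\delta\Imag t^{l-2}$.
So $T=2\sign\delta$ for $l=3$ and $T=0$ for $l=4$, which proves (iii).
\end{proof}

\begin{corollary}
\label{cor:six}
Every CMC torus satisfies $2m\geq6+\Delta$ and $2m\geq\frac12g^2$.
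If $p_*$ is not an open cusp, then $2m\geq8+\Delta$.
If $g\geq4$, then $m\geq5$.
Further, $S_0\geq g+3$, and $S_0\geq g+5$ if $p_*$ is an open cusp.
\end{corollary}
\begin{proof}
The bounds involving $\Delta$ follow from~\eqref{eq:main} and Lemma~\ref{lem:local}(iii), together with Lemmas~\ref{lem:minimum} and~\ref{lem:local}(i) for an open cusp.
The bounds on $S_0$ follow in the same way from~\eqref{eq:S} and~\eqref{eq:main} for the lattice $\Lambda_0$, using (ii) in place of (iii).

If $q$ equals the same half period over two different values of $\lambda$ in the closed unit disc, then we get at least four unordered mixed solutions.
If one of the two values is $\lambda_*$, then these have multiplicity at least $2$.
Let $\mu_c$ be the number of branch points in $\Sigma_+\setminus\{p_0\}$ with $q=c$, increased by $2$ if $c=q(p_*)$.
Then $\sum_c\mu_c=g+2$ and $\Delta\geq2\sum_c\mu_c(\mu_c-1)-4$.
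As there are four half periods,
\[
2m\geq2+\tfrac12(g+2)^2-2(g+2)=\tfrac12g^2.
\]
If $g\geq4$, then two among $\lambda_*$ and the $g$ branch values share a half period, so $\Delta\geq4$ and $2m\geq10$.
\end{proof}

\section{Spectral Genus Two and Three}
\label{sec:low}

It remains to exclude $m=3$ when $g\leq3$.
In this case~\eqref{eq:main} leaves no room for crossings of the boundary curve, and we can read off $n$ from its shape.
Lemma~\ref{lem:three} does this for $g=3$.
Lemma~\ref{lem:two} does it for $g=2$, where it also identifies the case $m=4$.

We begin with a formula for $n$.
If $g=2$, then $\Sigma_+$ has genus one and one boundary circle.
If $g=3$, then it has genus one and two boundary circles, which are exchanged by $\sigma$.
The group $H_1(\Sigma)$ is generated by $H_1(\Sigma_+)$ and by cycles that $\rho$ reverses, and the periods of $\dd q$ on the latter vanish.
So $\Lambda_0$ is the group of periods on $\Sigma_+$.
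Suppose that the boundary curves are contractible in $E$, which is automatic for $g=2$.
Lift them from $\bbC/\Lambda_0$ to closed curves in $\bbC$, and let $\omega(x)$ be the sum of their winding numbers about $x$.
Capping them off in $\bbC$ gives a map from a closed torus to $\bbC/\Lambda_0$ that is onto in homology, so it has degree $d=\pm1$.
Therefore, away from the boundary curves,
\begin{equation}
\label{eq:degree}
n_0(x)=d+\sum_{\kappa\in\Lambda_0}\omega(x+\kappa),
\qquad
n(x)=dN+\sum_{\kappa\in\Lambda}\omega(x+\kappa).
\end{equation}

\begin{lemma}
\label{lem:three}
If $g=3$, then $m\geq4$.
\end{lemma}
\begin{proof}
Suppose that $m=3$.
Then $p_*$ is an open cusp, $\Delta=0$, and every surplus other than $s(\lambda_*)$ is at most $2$.
In particular no branch point is exceptional.
As $\Delta=0$, the three branch values and $\lambda_*$ account for all four half periods, and $2q\neq0$ over every other point of the punctured closed disc.
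So~\eqref{eq:S} gives $S=1+3+6+2=12$.

Two boundary points $p,p'$ over different values of $\lambda$ with $M(p)=M(p')$ would give the mixed solution $(p,\sigma p')$.
Hence $M(\partial\Sigma_+)$ consists of two Jordan curves $C$ and $-C$ that meet only at $c=M(p_*)$.
There they have cusps with opposite horns, and $n$ drops by one on entering either horn.

Suppose that $C$ is not contractible.
Then the two curves are parallel, and their complement consists of an annulus, which contains both horns, and a disc, which is a second annulus pinched at $c$.
So $n=j$ on the disc and $n=j-1$ on the annulus, for some integer $j$.
The involution $x\mapsto-x$ preserves the disc and has exactly one fixed point in it.
The two remaining half periods lie in the annulus, and the point $c+y/2$ lies in the disc.
Thus $S=4j-2$, which contradicts $S=12$.

So $C$ bounds a disc.
This disc and its negative cannot be nested, by symmetry, so their interiors are disjoint.
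Near $c$ they are therefore the two horns.
It follows that $\omega\leq0$, and~\eqref{eq:degree} gives $S_0\leq4$.
This contradicts Corollary~\ref{cor:six}.
\end{proof}

\begin{lemma}
\label{lem:two}
If $g=2$, then $m\geq4$.
If $m=4$, then $N=3$ and $(\varphi_1,\varphi_2)=(\frac\pi3,\frac\pi3)$.
\end{lemma}
\begin{proof}
Suppose that $m\leq4$, so that $p_*$ has type $(2,3)$ and $\Delta\leq2$.
Choose $e$ as in (S5), and choose $y$ to be also a regular value of $q(p)+q(p')$ on $\partial\Sigma_+\times\partial\Sigma_+$.
Let $R$ be the number of unordered solutions of~\eqref{eq:pairs} with both entries on $\partial\Sigma_+$.
We estimate $S+R$ in two ways.

The number $R$ counts the chords of the lifted boundary curve $C$ whose midpoint lies in $\frac12(y+\Lambda)$.
By the argument of Hopf's chord theorem~\cite{Hopf1937}, such a point $x$ is the midpoint of at least $|\omega(x)|$ chords.
Indeed, if $\omega=\omega(x)\neq0$, then $\log(C-x)$ is a closed curve that winds once around the cylinder $\bbC/2\pi i\omega\bbZ$.
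Its translate by $\pi ij$ has the same range of real parts, so the two curves meet.
They meet transversally, and hence at least twice.
The $|\omega|$ odd residues $j$ modulo $2\omega$ thus give at least $2|\omega|$ ordered pairs, as claimed.
With~\eqref{eq:degree} we have
\[
S=4dN+\sum\omega(x),\qquad R\geq\sum|\omega(x)|,
\]
where the sums are over $\frac12(y+\Lambda)$.
Since $R\leq S$ by Lemma~\ref{lem:count}, we must have $d=1$.
Adding the two relations and keeping only the terms in $\frac12(y+\Lambda_0)$ gives
\begin{equation}
\label{eq:SR lower}
S+R\geq4N+2(S_0-4).
\end{equation}

For the upper bound, we sort the real solutions by their limits as $y\to0$.
At most $\Delta$ of them tend to mixed pairs.
A limit $(p,\sigma p)$ requires a root of $b_e$, so it lies over $\lambda_*$.
There the equations reduce to $t'=-t+O(t^2)$ and $2\delta t^3+O(t^4)=y_2$, which have one real solution.
No real solution tends to $(p_*,p_*)$ or $(\sigma p_*,\sigma p_*)$, since $q_e$ has a strict extremum on $\partial\Sigma_+$ at these points.
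As $\Delta<4$, there is at most one further value of $\lambda$ with $2q=0$, besides $\lambda_*$ and the two branch values.
If it lies in the open disc, then $x(\lambda)=2$ by (S5).
If it lies on $\bbS^1$, then $x(\lambda)=1$ and it adds $1$ to $R$.
To see the last claim, use $t=q_e-q_e(p)$ as a coordinate.
The equations say that $t'=-t$ and that a nonconstant even analytic function of $t$, which vanishes at $0$, equals $\pm|y|$.
The branch points are not exceptional, by (S5).
So~\eqref{eq:S} gives
\begin{equation}
\label{eq:SR upper}
S+R\leq(5+2m)+(1+\Delta)+2=8+2m+\Delta.
\end{equation}

By Corollary~\ref{cor:six}, either $S_0\geq7$ and $\Delta\leq2m-6$, or $S_0\geq5$ and $\Delta\leq2m-8$.
In both cases~\eqref{eq:SR lower} and~\eqref{eq:SR upper} give $4N+2\leq4m$, that is, $N\leq m-1$.
By (S4), the order of $(\varphi_1,\varphi_2)$ in $(\bbR/\pi\bbZ)^2$ divides $N$.
The triangle in (S6) contains no points of order $1$ or $2$, and its only point of order $3$ is $(\frac\pi3,\frac\pi3)$.
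The lemma follows.
\end{proof}

\section{The Least Index}
\label{sec:least}

We finally show that the three-lobed Wente torus has index $9$, and then state the main theorem.
This is the torus $\mathcal{W}_{4/3}$ of~\cite{Walter1987,Rossman2001}, and it has a nonsingular spectral curve of genus $2$.
Write $z=z_1+iz_2$.
After rescaling the coordinates of~\cite{Rossman2001} by $\sqrt8$, Walter's formula is
\[
u=2\artanh\big(\tau\cn_{k_1}(\alpha_1z_1)\cn_{k_2}(\alpha_2z_2)\big),
\qquad k_j=\sin\beta_j,\qquad\tau^2=\tan\beta_1\tan\beta_2,
\]
with $\beta_1\approx12.7898^\circ$ and $\beta_2\approx65.3550^\circ$.
The two elliptic factors have periods $X_1\approx1.1585$ and $X_2\approx2.2399$.
We have $\tau^2\approx0.4948$, and the mean value of $\cn_{k_2}^2$ is $1-\frac12k_2^{-2}\approx0.3948$.
The period lattice $\Gamma_0$ of $u$ is generated by $\frac12(X_1\pm iX_2)$, and it is dual to $\Lambda_0$.
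The torus closes on the sublattice $\Gamma$ of index $3$ generated by $\frac12(3X_1+iX_2)$ and $iX_2$.
So this is the torus with $(\varphi_1,\varphi_2)=(\frac\pi3,\frac\pi3)$ and $N=3$.
The coordinates are curvature line coordinates, which means that $\lambda_*=\pm1$.
The numerical values are used only in the first step of the following proof.

\begin{lemma}
\label{lem:wente}
The three-lobed Wente torus has index $9$, and its spectral curve has no exceptional points.
\end{lemma}
\begin{proof}
\emph{The boundary curve.}
Write the multipliers along $X_1$ and $iX_2$ as $e^{i\xi_1}$ and $e^{i\xi_2}$, and use $(\xi_1,\xi_2)$ as linear coordinates on the $M$-plane.
Parametrize $\partial\Sigma_+$ by $\lambda=e^{2i\psi}$ with $\psi\in\bbR/2\pi\bbZ$.
On the line $z_1=X_1/4$ we have $u=0$.
After a constant diagonal gauge, the system~\eqref{eq:lax} along this line has off-diagonal entries $\pm2\sin\psi$.
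Its diagonal entries are imaginary, independent of $\psi$, and of mean zero.
So its holonomy is an analytic unitary function of $\sin\psi$, with speed at most $2X_2$, and it is the identity when $\sin\psi=0$.
The same holds on the line $z_2=X_2/4$, with $\cos\psi$ and $X_1$.
Hence, after a translation by an element of $2\pi\bbZ^2\subset\frac12\Lambda_0$, the lifted boundary curve is
\[
C(\psi)=\big(F_1(\cos\psi),F_2(\sin\psi)\big),\qquad F_j(0)=0,\quad|F_j'|\leq2X_j.
\]
The functions $F_j$ are odd, by the symmetry $\sigma$.
In particular $|F_1|<2.32$ on $[-1,1]$.

On the line $z_1=0$ and at $\lambda=-1$, the coefficient matrix is $U+V$ times a constant matrix with eigenvalues $\pm i$.
So $F_2(1)\equiv\pm I$ modulo $2\pi$, where $I=\int_0^{X_2}2\cosh u\,\dd z_2$.
On this line
\[
1+2\tau^2\cn_{k_2}^2\leq\cosh u\leq1+\frac{2\tau^2}{1-\tau^2}\cn_{k_2}^2,
\]
which gives $6.2<I<7.96$ and so $|I-2\pi|<1.7$.
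As $|F_2(1)|\leq2X_2<4.5<2\pi-1.7$, it follows that $|F_2(1)|<1.7$.
Then $|F_2|<\frac12(4.5+1.7)<\pi$ on $[-1,1]$.
So $C$ lies in the open square $(-\pi,\pi)^2$.

The only point of $\frac12\Lambda_0$ in this square is the origin.
The only other points of $\frac12\Lambda$ in it are $\pm c$, where $c=(\frac{2\pi}3,0)$.
By (S4) and (S6) the cusps are at $\pm c$, and so $\lambda_*=1$.
Thus $\dd\xi_2$ has a double root at $\lambda=1$ and a root at $\lambda=-1$.
It has no others, so $F_2$ is strictly monotone and $|\omega|\leq1$.
By (S5) some linear coordinate is monotone between the cusps, and its extrema there are nondegenerate.
So the branches of each cusp leave in the direction of the other cusp.
As $C$ meets the axis $\xi_2=0$ only at $\pm c$, we have $\omega=0$ near the cusps outside the horns.

The translates of the square by $\Lambda_0$ do not cover the plane, so $d=1$ in~\eqref{eq:degree}.
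Therefore $S_0(y)\leq5$ for all $y$ near $0$, and $S_0(y)=4$ when $y$ approaches $\pm2c$ from a generic direction.
One of these four preimages tends to a cusp, so $S_0(\pm2c)\leq3$.
Since $\Lambda/\Lambda_0=\{0,\pm2c\}$, we also get $S\leq13$.
With $m\geq4$ and $x(\lambda_*)=2$, equation~\eqref{eq:S} shows that there are no exceptional points.

\emph{The index.}
Let $\iota(y)$ be the index of $Q$ on the functions with multipliers $\exp(y\bar\gamma-\bar y\gamma)$ along $\Gamma_0$.
Decomposing under $\Gamma_0/\Gamma$ and using Lemmas~\ref{lem:lower} and~\ref{lem:upper}, we have
\[
9\leq\ind(f)=\iota(0)+\iota(2c)+\iota(-2c)-1\leq\iota(0)+5.
\]
We also have $\iota(y)\leq5$ for small $y\neq0$.
It therefore suffices to show that $\iota(0)<\iota(y)$ for some arbitrarily small $y\neq0$.

The potential $\cosh2u$ has the periods $X_1/2$ and $iX_2/2$ and is even in both variables.
Take the character $y$ of $\Gamma_0$ with the value $e^{i\beta}$ on both generators.
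The corresponding functions split according to their multiplier $\pm1$ along $iX_2/2$ and their parity in $z_2$.
The index on each of the four summands is lower semicontinuous in $\beta$.
Consider the summand of functions that are odd in $z_2$ and have the multipliers $-e^{i\beta}$ along $X_1/2$ and $-1$ along $iX_2/2$.

The Jacobi field $\partial u/\partial z_2$ has a strict sign in the rectangle $|z_1|<X_1/4$, $0<z_2<X_2/2$, and it vanishes on the boundary.
So $Q\geq0$ on functions supported in this rectangle.
For $\beta=0$, a real function $\phi$ in our summand has a zero on every horizontal line.
The potential decreases in $z_1$ on $[0,X_1/4]$, so Steiner symmetrization of $|\phi|$ in the periodic variable $z_1$ does not increase $Q$~\cite{Kawohl1985}.
The result vanishes on the boundary of the rectangle.
Hence the summand has index $0$ for $\beta=0$.

For small $\beta\neq0$, restrict $\partial u/\partial z_2$ to $|z_1|\leq X_1/4$ and extend it with the multiplier $-e^{i\beta}$.
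This gives an $H^1$ function in the summand with $Q=0$.
It is not smooth, so it is not in the kernel of $\calJ$, and $Q$ cannot be semidefinite.
Hence the index of the summand is at least $1$, and $\iota(0)<\iota(y)$ as required.
\end{proof}

\begin{theorem}
\label{thm:main}
Let $f$ be an immersion of a torus into $\bbR^3$ with constant mean curvature and spectral genus $g$.
\begin{enumerate}
\item[(i)]
The Morse index satisfies $\ind(f)\geq9$ and $\ind(f)\geq\frac12g^2+1$.
\item[(ii)]
The three-lobed Wente torus has index $9$.
\item[(iii)]
If $g\neq3$ and $f$ is not the three-lobed Wente torus, up to similarity and reparametrization, then $\ind(f)\geq11$.
\end{enumerate}
\end{theorem}
\begin{proof}
We have $\ind(f)\geq2m+1$ by Lemma~\ref{lem:lower}.
Corollary~\ref{cor:six} and Lemmas~\ref{lem:three} and~\ref{lem:two} give $m\geq4$ and $2m\geq\frac12g^2$, which proves (i).
Part (ii) is Lemma~\ref{lem:wente}.

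For (iii), suppose that $g\neq3$ and $m=4$.
Then $g=2$ by Corollary~\ref{cor:six}.
By Lemma~\ref{lem:two} and (S6), the curve $\Sigma$, the Sym point and the lattice are those of the three-lobed Wente torus.
A singular point of the spectral curve of $f$ would lie off $\bbS^1$, because the holonomy is unitary there.
Over it we would have $2q=0$, and either two points of $\Sigma$ or a branch point with $\dd q=0$.
This would give an exceptional point, contrary to Lemma~\ref{lem:wente}.
So the spectral curve is nonsingular of genus $2$.
Such a curve determines $u$ up to translation~\cite{Knopf2017}, and hence $f$ is the Wente torus.
\end{proof}

We have not decided whether some torus of spectral genus $3$ also has index $9$.
Such a torus would have nontrivial isospectral deformations, so the Wente torus is in any case the only torus of least index without them.
Our method says nothing about the conjecture of~\cite{Lima2001} for surfaces of genus at least two, nor does it decide whether the Wente torus also has the least area.

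\end{document}
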